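\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[utf8]{inputenc}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cG{{\mathcal G}}
\def\dbar{\bar\partial}
\def\Re{\mathrm{Re}\,}

\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\newtheorem{re}[thry]{Remark}

\begin{document}

\title[Generic vanishing and global shells]{A generic vanishing theorem for locally conformally Kähler manifolds. Global shells in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results about a compact complex manifold $X$ with a locally conformally Kähler (LCK) metric which is not globally conformally Kähler. The first needs no further assumption: apart from a discrete set of exceptions, the flat line bundles associated with the multiples of the Lee class have no cohomology. In particular $\chi(X,\cO_X)=0$.

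The second is a counterpart, in arbitrary dimension, of the global spherical shell conjecture for class VII surfaces. Unless its Lee classes are confined to a proper real analytic subset of $H^1(X,\R)$, as happens for Inoue surfaces, $X$ is produced by a generalized Kato surgery: a non-separating real hypersurface of $X$ bounds a compact Kähler manifold $\hat B$, and $X$ is recovered from a bimeromorphic map of $\hat B$ onto a domain in its interior. If the metric is exact and its Lee class is proportional to an integral class, then $X$ embeds in a Hopf manifold. As an application, every LCK manifold with the homotopy type of $S^1\times S^{2n-1}$ contains a non-separating strictly pseudoconvex homotopy sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\hat B$ be a compact domain with smooth boundary in a complex manifold of dimension $n\geq 2$, and let $B$ be such a domain in the interior of $\hat B$. Let $F:\hat B\dashrightarrow B$ be a bimeromorphic map which extends to a biholomorphism between neighborhoods of $\partial\hat B$ and $\partial B$. Identifying these neighborhoods gives a compact complex manifold
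$$X(\hat B,B,F):=(\hat B\setminus \mathring B)/F\ . \eqno{(K)}$$
Kato \cite{Ka} showed that the manifolds with a global spherical shell are those obtained when $B$ is a ball and $F$ is a modification. The global spherical shell conjecture predicts that all minimal class VII surfaces with $b_2>0$ arise in this way. It motivates Teleman's program for producing curves on these surfaces \cite{Te1}, \cite{Te2}, and in particular the article \cite{Te3}, which is our starting point. A proof of the conjecture has recently been announced in \cite{Op}; see \cite{Li} for a detailed account. These works rely on facts specific to surfaces, such as the definiteness of the intersection form.

Which non-Kählerian manifolds of higher dimension are produced by $(K)$? A natural framework for this question is locally conformally Kähler (LCK) geometry \cite{OV3}. A Hermitian form $g$ is LCK if $dg=\theta\wedge g$ for a closed 1-form $\theta$, and is called strict if the Lee class $[\theta]$ does not vanish. Among the compact examples are the submanifolds of Hopf manifolds, the Kato surfaces \cite{Br} and many Kato manifolds \cite{IOP}. There are also examples of arithmetic origin: most Inoue surfaces, on which the Lee class is unique \cite{AD}, and some of the manifolds of Oeljeklaus and Toma \cite{OT}. The basic structure theorem is due to Ornea and Verbitsky \cite{OV1}: if $n\geq 3$ and the Kähler covering has a positive automorphic potential, then the manifold embeds in a Hopf manifold. There the potential provides a strictly pseudoconvex shell from the outset. Our problem is to construct a shell when no potential is given.

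The first part of the article concerns an arbitrary compact strict LCK manifold $X$. As in \cite{Te3}, we twist by a non-compact family of flat line bundles, here the bundles $\cL_s$ associated with the classes $s[\theta]$, $s\in\C$. We prove (Theorem \ref{vanishing}) that {\it all the cohomology of $\cL_s$ vanishes for $s$ outside a discrete set. In particular $\chi(X,\cO_X)=0$.} For surfaces this follows from the Riemann-Roch theorem and the classification. For metrics with potential, generic vanishing was obtained in \cite{OVV}.
\\

The second part contains the structure theorem. We say that $g$ has rank one if the periods of $\theta$ form a group $\ell\Z$ with $\ell>0$, which is automatic when $b_1(X)=1$. We then call $c=e^{-\ell}$ the dilatation of $g$. Suppose that one of the following holds:
\begin{itemize}
\item $X$ has an LCK metric of rank one whose dilatation lies outside a finite set of algebraic numbers, determined by the topology of the associated covering;
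\item the set of non-zero Lee classes of $X$ is non-empty and is not contained in a proper real analytic subset of $H^1(X,\R)$.
\end{itemize}
We prove (Proposition \ref{flex} and Theorem \ref{main}) that {\it $X$ is then of the form $(K)$, where $\hat B$ is Kähler and carries a topologically trivial line bundle whose sections define a generically immersive meromorphic map.} These sections replace the coordinate functions of Kato's ball. One cannot expect $B$ to be a ball in general, as the quotients of cones over projective manifolds show.

We obtain a complete answer for exact metrics, i.e.\ those of the form $g=d\lambda-\theta\wedge\lambda$. We prove (Theorem \ref{exact}) that {\it a compact complex manifold with an exact LCK metric of rank one embeds in a Hopf manifold}. It therefore has another LCK metric with potential. The twisted $\partial\dbar$-lemma, which would produce a potential directly, was proposed in \cite{OV2} and fails in general \cite{Go}. As a consequence, Kodaira's theorem on the complex structures on $S^1\times S^3$ \cite{Ko} has an analogue for LCK manifolds of any dimension (Corollary \ref{sphere}). For non-exact metrics we do not prove that the shell can be chosen pseudoconvex; see Remark \ref{open}.

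The proofs take place on the infinite cyclic covering, which has a large end and a small end. We round off the periods of its Kähler form to obtain a line bundle which is positive at the large end and asymptotically trivial at the small end. The vanishing theorem allows us to construct many sections. They map the small end onto a set of finite volume in a projective space, and its closure gives the filling. We borrow from \cite{Op}, \cite{Li} the idea of using asymptotically trivial line bundles on the cyclic covering, together with Taubes' Fourier-Laplace method \cite{Ta}, but we use no result of \cite{Op} or \cite{Li}. The peak sections are those of Tian \cite{Ti}, and the filling by a holomorphic chain is in the spirit of Harvey and Lawson \cite{HL}.

\section{A generic vanishing theorem in LCK geometry}

\subsection{Weights and the degree map}

Throughout the article $X$ is a compact connected complex manifold of dimension $n\geq2$, and $g$ is a strict LCK metric on $X$ with Lee form $\theta$. We identify Hermitian metrics with positive $(1,1)$-forms, and we put $dd^c=\frac{i}{2\pi}\partial\dbar$. Let $Y$ be the smallest connected covering of $X$ on which $\theta$ is exact, and write $\theta=-dt$ on $Y$. Then
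$$\omega:=e^{t}g$$
is a Kähler form on $Y$, and the deck transformations are homotheties.

A form on $Y$ has {\it weight} $s\in\C$ if it is the product of $e^{st}$ and the lift of a form on $X$. For instance $\omega$ has weight 1, and $g$ is exact if and only if $\omega=d\lambda$ for a real 1-form $\lambda$ of weight 1. Let $A^{p,q}_s$ be the space of $(p,q)$-forms of weight $s$. Then $(A^{0,\bullet}_s,\dbar)$ is the Dolbeault complex of a flat, topologically trivial line bundle $\cL_s$ on $X$, which depends holomorphically on $s$.

\begin{lm}\label{H0}
For any holomorphic vector bundle ${\mathcal E}$ on $X$, the set of $s\in\C$ with $H^0(X,{\mathcal E}\otimes\cL_s)\ne0$ is closed and discrete.
\end{lm}

\begin{proof}
This set is analytic by Grauert's semicontinuity theorem, so it suffices to find a point outside it. Let $g_0$ be a Gauduchon metric conformal to $g$ \cite{Ga}. The degree of $\cL_1$ is $2\int_X dd^ct\wedge g_0^{n-1}$. If it vanished, there would be a real function $u$ on $X$ such that $h=t+u$ satisfies $dd^ch\wedge\omega^{n-1}=0$. Then
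$$d\big(e^{(1-n)h}d^ch\wedge\omega^{n-1}\big)=(1-n)\,e^{(1-n)h}\,dh\wedge d^ch\wedge\omega^{n-1}\ .$$
The form in parentheses has weight 0. Stokes' theorem on $X$ gives $dh=0$, which contradicts $[\theta]\ne0$.

Hence $\deg\cL_s=s\deg\cL_1$ takes arbitrarily negative values for real $s$. We conclude as in \cite{Te3}. Endow $\cL_s$ with a Hermite-Einstein metric and ${\mathcal E}$ with a fixed metric. When $\deg\cL_s$ is sufficiently negative, the mean curvature of ${\mathcal E}\otimes\cL_s$ is negative definite, so this bundle has no non-zero section (\cite{Kb}, Chapter III, Theorem 1.9).
\end{proof}

\subsection{The vanishing theorem}

\begin{thry}\label{vanishing}
Let $(X,g)$ be a compact strict LCK manifold of dimension $n\geq 2$. For all $s$ outside a closed discrete subset of $\C$ one has
$$H^q(X,\cL_s)=0\quad\hbox{for all } q\ .$$
In particular $\chi(X,\cO_X)=0$.
\end{thry}

\begin{proof}
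Let $\dbar^*$, $d^*$ be the formal adjoints with respect to $\omega$. They lower the weight by 1. Since $\omega$ is Kähler,
$$\Delta:=\dbar\dbar^*+\dbar^*\dbar=\tfrac12(dd^*+d^*d):A^{0,q}_s\to A^{0,q}_{s-1}\ .$$
The operators $P^q_s:=e^{(1-s)t}\Delta e^{st}$ descend to $X$. They are elliptic of index 0, they depend holomorphically on $s$, and their principal symbol does not depend on $s$.

Fix $q$ and suppose that $2\,\Re s=q+1-n$. The Hodge operator raises the weight of a $k$-form by $n-k$. Therefore, for $\alpha\in A^{0,q}_s$, the forms $\alpha\wedge *d\bar\alpha$ and $d^*\alpha\wedge*\bar\alpha$ which appear in Green's formula have weight 0. So we can integrate by parts on $X$:
$$2\int_X\langle\Delta\alpha,\alpha\rangle\,\omega^n=\int_X\big(|d\alpha|^2+|d^*\alpha|^2\big)\,\omega^n\ .$$
If $\Delta\alpha=0$, then $\bar\alpha$ is a closed $(q,0)$-form, hence a holomorphic section of $\Omega^q_X\otimes\cL_{\bar s}$. By Lemma \ref{H0} there is a point $s$ on this line at which $P^q_s$ is injective, hence invertible. By the analytic Fredholm theorem, $P^0_s,\dots,P^n_s$ are all invertible for $s$ outside a closed discrete set.

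For such an $s$, the operator $\Delta$ is an isomorphism of complexes $(A_s^{0,\bullet},\dbar)\to (A_{s-1}^{0,\bullet},\dbar)$. It is also homotopic to zero, via $\dbar^*$. So both complexes are exact. Finally $\chi(X,\cO_X)=\chi(X,\cL_s)=0$.
\end{proof}

\subsection{The $\dbar$-equation on a cyclic covering}\label{cyclic}

Suppose now that $g$ has rank one. The deck group of $Y$ has a generator $\gamma$ with
$$t\circ\gamma=t-\ell\ ,\qquad \gamma^*\omega=c\,\omega\ ,\qquad c=e^{-\ell}<1\ .$$
The function $t$ is proper and $Y$ has two ends: the {\it small end} $t\to-\infty$ and the {\it large end} $t\to+\infty$. We write $u=O(e^{\delta t})$ when $e^{-\delta t}u$ and all its covariant derivatives are bounded with respect to $g$.

Call $\delta\in\R$ {\it regular} if $\cL_s$ has no cohomology whenever $\Re s=\delta$. Since $\cL_{s+2\pi i/\ell}\simeq\cL_s$, Theorem \ref{vanishing} shows that the non-regular numbers form a closed discrete set. Let $W^k_\delta$ be the space of forms $u$ with $e^{-\delta t}u\in W^{k,2}(Y,g)$, let $\dbar^*_\delta$ be the formal adjoint of $\dbar$ in $W^0_\delta$, and put $D_\delta:=\dbar+\dbar^*_\delta$.

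\begin{pr}\label{periodic}
Let $\delta$ be regular.
\begin{enumerate}[(i)]
\item On $(0,\bullet)$-forms, $D_\delta:W^{k+1}_\delta\to W^k_\delta$ is an isomorphism for every $k\geq0$.
\item A $\dbar$-closed $(0,2)$-form $\sigma\in\bigcap_kW^k_\delta$ can be written as $\dbar\beta$ with $\beta=O(e^{\delta t})$.
\end{enumerate}
\end{pr}

\begin{proof}
(i) The operator $e^{-\delta t}D_\delta e^{\delta t}$ is $\gamma$-invariant. The Fourier transform along the deck group \cite{Ta} identifies it with the direct integral, over $y\in\R/\frac{2\pi}{\ell}\Z$, of the operators $\dbar+\dbar^*$ of the line bundles $\cL_{\delta+iy}$ on $X$. These are invertible by Hodge theory. Their inverses are uniformly bounded because $y$ runs through a circle.

(ii) Take $\beta=\dbar^*_\delta D_\delta^{-2}\sigma$ and use the Sobolev embedding theorem.
\end{proof}

\section{Global shells}

\subsection{Flexible metrics}

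Let $g$ have rank one. For a compactly supported form $\eta$ on $Y$, the locally finite sum
$$S\eta:=\sum_{k\in\Z}c^k(\gamma^{-k})^*\eta$$
has weight 1. We call $g$ {\it flexible} if $\omega=S\eta$ for a {\it closed} real 2-form $\eta$ with compact support.

\begin{pr}\label{flex}
\begin{enumerate}[(i)]
\item An exact LCK metric of rank one is flexible.
\item The eigenvalues of $\gamma^*$ on $H^3_c(Y,\R)$ form a finite set of algebraic numbers. If $g$ has rank one and $c$ is not in this set, then $g$ is flexible.
\item There is a proper real analytic subset $Z\subset H^1(X,\R)$ such that, if $X$ has a strict LCK metric of any rank with Lee class outside $Z$, then it has a flexible one.
\end{enumerate}
\end{pr}

\begin{proof}
Let $\chi$ be a compactly supported function with $\sum_k\chi\circ\gamma^k=1$. Then $S(\chi\alpha)=\alpha$ for any form $\alpha$ of weight 1. If $\omega=d\lambda$ with $\lambda$ of weight 1, we can take $\eta=d(\chi\lambda)$. This proves (i).

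(ii) The space $H^3_c(Y,\Q)$ is a finitely generated $\Q[\gamma^{\pm1}]$-module. The eigenvalues come from its torsion submodule, which has finite dimension over $\Q$. This gives the first claim.

Put $\alpha:=d(\chi\omega)$. Since $S\alpha=0$, the closed form $\zeta:=\sum_{k\geq1}c^{k-1}(\gamma^{-k})^*\alpha$ has compact support, and $(\gamma^*-c)\zeta=\alpha$. So $\gamma^*-c$ annihilates $[\zeta]\in H^3_c(Y,\R)$. If $c$ is not an eigenvalue, then $\zeta=d\nu$ with $\nu$ compactly supported. The form $\eta:=\chi\omega-(\gamma^*-c)\nu$ is closed, and $S\eta=\omega$ because $S\gamma^*=cS$.

(iii) For a closed real 1-form $a$ on $X$ put $d_a:=d-a\wedge$ and $\dbar_a:=\dbar-a^{0,1}\wedge$. The dimensions of the cohomology spaces of $(A^\bullet(X),d_a)$ and $(A^{0,\bullet}(X),\dbar_a)$ depend only on $[a]$, and they take their minimal values outside a proper real analytic subset $Z$. By Theorem \ref{vanishing}, the minimal values for the second complex are 0.

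Suppose that $[\theta]\notin Z$, and let $a$ vary near $\theta$ in a linear space of representatives of $H^1(X,\R)$. The Green operators of both complexes depend continuously on $a$. So $g$ belongs to a continuous family of real $d_a$-closed forms $g_a$, and $g_a^{0,2}=\dbar_a\beta_a$ with $\beta_a\to0$ in ${\mathcal C}^\infty$ as $a\to\theta$. For $a$ near $\theta$ the form $g_a-d_a(\beta_a+\bar\beta_a)$ is an LCK metric with Lee form $a$. Choose $a$ of rank one with transcendental dilatation and apply (ii).
\end{proof}

From now on $g$ is flexible, and $\omega=S\eta$ as above. The closed real 2-form
$$\Omega_\delta:=\sum_{k\in\Z}c^{\delta k}(\gamma^{-k})^*\eta$$
has weight $\delta$, and it tends to $\omega$ on compact sets as $\delta\to1$. We fix a regular $\delta\in(0,1)$ so close to 1 that
\begin{equation}\label{taming}
\Omega_\delta^{1,1}\geq\tfrac12e^{\delta t}g\ .
\end{equation}

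Put $Y_T:=\{t<T\}$ and $\Sigma_T:=\{t=T\}$. The class $[\theta]/\ell$ is integral and primitive, so it is dual to a connected hypersurface \cite{MP}. After a conformal change of $g$, which does not affect $\omega$, we may therefore assume from the start that 0 is a regular value of $t$ and that $\Sigma:=\Sigma_0$ is connected. Then $Y_T$ is connected for $T$ near 0.

\subsection{Line bundles with many sections}

\begin{lm}\label{bundle}
There is a holomorphic Hermitian line bundle $L$ on $Y$ with the following properties.
\begin{enumerate}[(a)]
\item Its Chern form $\Theta$ satisfies $\Theta-\omega=O(e^{\delta t})$.
\item On some $Y_{T}$ it has a unitary trivialization in which $\dbar_L=\dbar-\xi$, with $\xi=O(e^{\delta t})$.
\end{enumerate}
\end{lm}

\begin{proof}
Since $H^2_c(Y,\R)=H^2_c(Y,\Z)\otimes\R$, we can write $\eta=\sum_ja_j\eta_j+d\mu$. Here the sum is finite, $a_j\in\R$, $\mu$ has compact support, and $\eta_j$ is the Chern form of a Hermitian line bundle with connection $L_j$, which is trivial together with its connection outside a compact set. Put
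$$\omega':=\sum_{k\leq0}(\gamma^{-k})^*\Big(\sum_j\lfloor a_jc^k\rfloor\,\eta_j+c^kd\mu\Big)\ .$$
This is the Chern form of a unitary connection on the locally finite tensor product $L:=\bigotimes_{j,\,k\leq0}(\gamma^{-k})^*L_j^{\lfloor a_jc^k\rfloor}$, and this connection is trivial near the small end.

The difference $\omega'-\omega$ is $O(1)$ at the large end and $O(e^t)$ at the small end, so it belongs to $\bigcap_kW^k_\delta$. Its $(0,2)$-part is $\omega'^{\,0,2}$, which is $\dbar$-closed. By Proposition \ref{periodic} it equals $\dbar\beta$ with $\beta=O(e^{\delta t})$. Add $2\pi i(\beta+\bar\beta)$ to the connection. The new Chern form $\Theta=\omega'-d(\beta+\bar\beta)$ has type $(1,1)$, so the new connection defines a holomorphic structure. Properties (a) and (b) hold, with $\xi=-2\pi i\beta$.
\end{proof}

By a {\it system} we mean a holomorphic Hermitian line bundle on $Y$ with holomorphic sections $s_0,\dots,s_N$, not all zero, such that at the small end the Chern form is $O(e^{\delta t})$ and $|s_i|\to0$. We denote a system by the meromorphic map $\Phi=[s_0:\dots:s_N]$ which it defines. We say that $\Phi$ {\it embeds} a compact set if, on a neighborhood of this set, it has no base point and is an injective immersion. If $\Phi$, $\Phi'$ are systems, so are $\Phi\circ\gamma^{\pm1}$ and the Segre product $(\Phi,\Phi')$.

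\begin{pr}\label{sections}
Every compact subset of $Y$ is embedded by a system. Its line bundle can be taken to be a translate $(\gamma^{k})^*L$ of any given $L$ with the properties (a), (b).
\end{pr}

\begin{proof}
Endow $Y$ with a Hermitian metric equal to $g$ for $t\leq0$ and to $\omega$ for $t\geq1$. This metric is complete. We define $L^2$ norms using a positive weight equal to $e^{-2\delta t}$ for $t\leq0$ and to 1 for $t\geq1$. By (b) and interior elliptic estimates, an $L^2$ holomorphic section of $L$ satisfies $|s|\leq Ce^{\delta t}$ for $t\leq 0$. So finitely many such sections, not all zero, form a system.
\\ \\
{\it Step 1.} The operator $\dbar_L$ on $L^2$ sections has closed range.
\\

Let $T$ be large. We claim that
$$\|u\|^2\leq C\big(\|\dbar_Lu\|^2+\|\dbar_L^*u\|^2\big)$$
for $L$-valued $(0,1)$-forms $u$ with compact support in $\{|t|>T\}$. On $\{t<-T\}$ this follows from Proposition \ref{periodic} (i), because $\dbar_L+\dbar_L^*$ differs from $D_\delta$ by a term of order zero and of norm at most $Ce^{-\delta T}$. On $\{t>T\}$ it follows from the Bochner-Kodaira inequality, because $\Theta-\omega$ and the Ricci form of $\omega$ tend to 0 with respect to $\omega$.

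Using a partition of unity we get the same inequality for all compactly supported $u$, with an extra term $C\int_{|t|\leq T+1}|u|^2$ on the right. On a complete manifold this estimate in degree $(0,1)$ implies that the range of $\dbar_L$ in this degree is closed (\cite{Ho}, Section 1.1; \cite{MM}, Section 3.1). So for every smooth compactly supported section $\sigma$ there is an $L^2$ holomorphic section $s$ with
\begin{equation}\label{approx}
\|s-\sigma\|\leq C\|\dbar_L\sigma\|\ .
\end{equation}
{\it Step 2.} Peak sections at the large end.
\\

The homotheties $\gamma^k$ bring any point into a fixed compact set. Fix $\varepsilon>0$ and $R>2$. In view of (a), every point $x$ with $t(x)$ large enough is the center of a coordinate ball $\{|z|<3R\}$ on which $\omega$ and $\Theta$ are as close as we wish to $dd^c|z|^2$ in the ${\mathcal C}^\infty$ topology. On this ball $L$ has a holomorphic frame $e_x$ with $\big|\log|e_x|^2+|z|^2\big|\leq\varepsilon$ for $|z|\leq 2R$.

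Put $z_0:=1$ and $\sigma_{x,i}:=\chi(|z|/R)\,z_ie_x$ for $0\leq i\leq n$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. If $R$ is large enough in terms of $\varepsilon$, the $L^2$ and $L^\infty$ norms of $\dbar_L\sigma_{x,i}$ are at most $\varepsilon$. Let $s_{x,i}$ be given by (\ref{approx}). Interior estimates on balls of fixed size give
$$|s_{x,i}-\sigma_{x,i}|\leq C\varepsilon\ \hbox{ on }\{t\geq T\}\ ,\qquad \|s_{x,i}/e_x-z_i\|_{{\mathcal C}^1(\{|z|\leq1\})}\leq C\varepsilon\ ,$$
with $C$ independent of $x$ and $\varepsilon$.

Fix a small $\varepsilon$, and let $T_0\geq T$ be such that this construction applies for $t(x)\geq T_0$. Then $s_{x,0},\dots,s_{x,n}$ embed the ball $b_x:=\{|z|\leq1\}$. If $x,y\in\{t\geq T_0\}$, $y\notin b_x$ and $x\notin b_y$, then
$$|s_{x,0}(x)|,\ |s_{y,0}(y)|\geq1-C\varepsilon\ ,\qquad |s_{x,0}(y)|,\ |s_{y,0}(x)|\leq e^{-1/2}+C\varepsilon\ ,$$
so these two sections separate $x$ and $y$. By compactness, finitely many sections embed any given compact subset of $\{t\geq T_0\}$. Any compact set is moved into this region by a power of $\gamma$.
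\end{proof}

\begin{re}\label{La}
Suppose that $\omega=d\lambda$ with $\lambda$ of weight 1. For $a>0$ let $L_a$ be the trivial Hermitian line bundle with connection $d-2\pi ia\lambda$. Its Chern form is $a\omega$, and it satisfies (b) on every $Y_T$. One has $\gamma^*L_a=L_{ca}$ and $L_a\otimes L_{a'}=L_{a+a'}$. So in the exact case we can take $L=L_1$, and all the systems constructed below are systems of sections of some $L_a$.
\end{re}

\subsection{Filling the small end}

We have no pseudoconvexity at the small end. The following estimate takes its place.

\begin{lm}\label{mass}
Let $T$ be a regular value of $t$, and let $U$ be an open subset of $\bar Y_T$ containing $\Sigma_T$. Let $\varphi:U\to\R$ be a smooth function such that the sets $\{\varphi\geq-R\}$ are compact, and let $\tau$ be a smooth $(1,1)$-form on $U$ with
$$0\leq\tau\leq Ce^{\delta t}g+dd^c\varphi\ .$$
Then $\int_U\tau^n<\infty$. Moreover there are smooth compactly supported functions $\chi_R:U\to[0,1]$, equal to 1 on $\{\varphi\geq-R\}$, such that
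$$\lim_{R\to\infty}\int_Ud\chi_R\wedge d^c\chi_R\wedge\tau^{n-1}=0\ .$$
\end{lm}

\begin{proof}
By (\ref{taming}), a positive multiple $\Omega$ of $\Omega_\delta$ satisfies $\Omega^{1,1}+dd^c\varphi\geq\tau$. Since $\Omega^n$ has weight $n\delta>0$, it is integrable on $Y_T$.

Let $\rho$ be a smooth convex function which is constant on $(-\infty,-3]$, equals the identity on $[-\frac12,\infty)$, and has $\rho',\rho''>0$ on $[-2,-1]$. The function $\varphi_R:=R\rho(\varphi/R)$ extends smoothly to $\bar Y_T$. It is constant outside a compact set, and it equals $\varphi$ near $\Sigma_T$ for large $R$. By Stokes' theorem,
$$I:=\int_{Y_T}(\Omega+dd^c\varphi_R)^n$$
is finite and does not depend on large $R$. Since $0\leq\rho'\leq1$, we have
$$\alpha:=\Omega^{1,1}+dd^c\varphi_R\geq\rho'\tau+R^{-1}\rho''d\varphi\wedge d^c\varphi\geq0\ ,$$
where $\rho'$, $\rho''$ are evaluated at $\varphi/R$. Put $\sigma:=\Omega^{2,0}$. The form $(\alpha+\sigma+\bar\sigma)^n-\alpha^n$ is a sum of positive multiples of the forms $\alpha^{n-2j}\wedge\sigma^j\wedge\bar\sigma^j$, which are non-negative. Hence $\int\alpha^n\leq I$, and
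$$\int_{\varphi>-R/2}\tau^n\leq I\ ,\qquad \int_{-2R\leq\varphi\leq-R}d\varphi\wedge d^c\varphi\wedge\tau^{n-1}\leq C'R\ .$$
Take $\chi_R:=\chi(\varphi/R)$, where $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$.
\end{proof}

Let $\Phi$ be a system which embeds $\Sigma$, and let $M=M_\Phi$ be the dense Zariski open subset of $Y$ where $\Phi$ has no base point and is an immersion. Let $\pi:\cG\to\P^N$ be the space of irreducible $n$-dimensional analytic germs in $\P^N$, described in Section \ref{germs}. Then $\Phi$ lifts to a local biholomorphism $\hat\Phi:M\to\cG$. We call $\Phi$ a {\it filling system} if $\hat\Phi$ is injective on $M\cap Y_\epsilon$ for some $\epsilon>0$. In this case we identify $M\cap Y_\epsilon$ with its image, and we denote by $W_\Phi$ the closure of $M\cap Y_0$ in $\cG$.

\begin{pr}\label{filling}
\begin{enumerate}[(i)]
\item Every compact subset of $Y$ is embedded by a filling system.
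\item For a filling system, $W_\Phi$ is a compact domain with smooth boundary $\Sigma$ in the normal space $\cG$, and $M\cap Y_0$ has full measure in it.
\item For two filling systems $\Phi_1$, $\Phi_2$, the identity of $M_{\Phi_1}\cap M_{\Phi_2}\cap Y_0$ extends to a bimeromorphic map $W_{\Phi_1}\dashrightarrow W_{\Phi_2}$.
\end{enumerate}
\end{pr}

\begin{proof}
{\it Step 1.} The number of sheets.
\\

Let $\Phi$ be any system which embeds $\Sigma$. Choose $\epsilon>0$ such that $\Phi$ embeds $\{-\epsilon\leq t\leq2\epsilon\}$ and $t$ has no critical point in this set. For $T\in[0,2\epsilon]$ and $\zeta\in\cG$ put
$$d_T(\zeta):=\#\big(\hat\Phi^{-1}(\zeta)\cap Y_T\big)\ .$$
Apply Lemma \ref{mass} to the complement $U$ of the base locus in $\bar Y_T$, with $\varphi=\log\sum|s_i|^2$ and $\tau=\Phi^*\omega_{FS}$. This is possible because $\tau-dd^c\varphi$ is the Chern form of the system. We find that the current $S_T:=\Phi_*[U]$ has finite mass. It is positive of bidimension $(n,n)$. It is rectifiable, being a limit in mass of smooth images of compact domains. For a smooth $(2n-1)$-form $\alpha$ on $\P^N$ we have
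$$\Big|\int_Ud\chi_R\wedge\Phi^*\alpha\Big|^2\leq C\int_Ud\chi_R\wedge d^c\chi_R\wedge\tau^{n-1}\cdot\int_U\tau^n\longrightarrow0\ .$$
So $S_T$ is closed on $\P^N\setminus\Phi(\Sigma_T)$. King's theorem \cite{Ki} states that a closed, positive, locally rectifiable current is an effective holomorphic chain. By Lemma \ref{count}, $d_T$ therefore agrees almost everywhere with a locally constant function $m_T$ on $\pi^{-1}(\P^N\setminus\Phi(\Sigma_T))$, whose support is proper over $\P^N\setminus\Phi(\Sigma_T)$.

Now let $T\leq\epsilon$. The sets $\Phi(\Sigma_T)$ and $\Phi(\Sigma_{2\epsilon})$ are disjoint, and
\begin{equation}\label{jump}
d_{2\epsilon}=d_T+{\bf 1}_{\hat\Phi(\{T\leq t<2\epsilon\})}\ .
\end{equation}
A point of $\pi^{-1}(\Phi(\Sigma_T))\setminus\hat\Phi(\Sigma_T)$ lies outside the compact set $\hat\Phi(\{T\leq t\leq2\epsilon\})$, so $d_T=d_{2\epsilon}$ near it. It follows that $m_T$ extends to a locally constant function on $\cG\setminus\hat\Phi(\Sigma_T)$, still equal to $d_T$ almost everywhere. It decreases by 1 when one crosses $\hat\Phi(\Sigma_T)$ outwards. The closure of $\{m_T\ne 0\}$ is proper over both $\P^N\setminus\Phi(\Sigma_T)$ and $\P^N\setminus\Phi(\Sigma_{2\epsilon})$, so it is compact.
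\\ \\
{\it Step 2.} Proof of (i) and (ii).
\\

Let $m$ be the value of $m_\epsilon$ on the connected collar $\hat\Phi(\{|t|<\epsilon\})$. If $m=1$, then $\Phi$ is a filling system. Indeed, $m_\epsilon$ then vanishes just outside $\hat\Phi(\Sigma_\epsilon)$, so the open set $\hat\Phi(M\cap Y_\epsilon)$ misses $\hat\Phi(\Sigma_\epsilon)$. This set is connected, so $m_\epsilon=1$ on it. A local biholomorphism whose fibers are almost all single points is injective.

In general choose $x$ in the collar such that the fiber $P$ of $\hat\Phi$ through $x$ in $Y_\epsilon$ has exactly $m$ points. For almost every $x'$ near $x$, the fiber through $x'$ then consists of one point near each point of $P$. Let $\Phi'$ embed $P\cup\{-\epsilon\leq t\leq2\epsilon\}$, and put $\Psi:=(\Phi,\Phi')$. If $\hat\Psi(x'')=\hat\Psi(x')$, there is a germ of biholomorphism $(Y,x'')\to(Y,x')$ commuting with $\Psi$. Hence
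\begin{equation}\label{product}
\hat\Psi(x'')=\hat\Psi(x'),\ x'\in M_\Phi\ \Longrightarrow\ x''\in M_\Phi,\ \hat\Phi(x'')=\hat\Phi(x'),\ \Phi'(x'')=\Phi'(x')\ .
\end{equation}
So $m=1$ for $\Psi$. Choosing $\Phi$ and $\Phi'$ to embed a given compact set as well, we obtain (i).

For a filling system one has $m_0\leq1$, with $m_0=1$ just inside $\Sigma$ and $m_0=0$ just outside. So $W_\Phi=\{m_0=1\}\cup\Sigma$, and (ii) follows from Step 1.
\\ \\
{\it Step 3.} Proof of (iii).
\\

Put $\Psi:=(\Phi_1,\Phi_2)$. By (\ref{product}), $\hat\Psi$ is injective on a dense open subset of $M_\Psi\cap Y_\epsilon$ for small $\epsilon$, so $\Psi$ is a filling system. The set $M':=M_{\Phi_1}\cap M_{\Phi_2}\cap Y_0$ is open and dense in $W_\Psi$, $W_{\Phi_1}$ and $W_{\Phi_2}$. By symmetry it suffices to compare $W_\Psi$ with $W_{\Phi_1}$.

The first Segre projection gives a holomorphic map $p:\mathring W_\Psi\to\P^{N_1}$ which extends $\Phi_1$. It is an immersion on a dense, smooth, Zariski open set $O$, so it lifts there to a map $\hat p$ into the space of germs. This lift is the identity on $M'$. By density, it maps the complement in $O$ of a collar of $\Sigma$ into the compact complement of the same collar in $W_{\Phi_1}$.

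The fiber product $\mathring W_\Psi\times_{\P^{N_1}}\mathring W_{\Phi_1}$ has dimension $n$, because $\pi$ has discrete fibers. The graph of $\hat p$ is a closed $n$-dimensional submanifold of its restriction over $O$. So the closure of this graph is a union of irreducible components of the fiber product. It is proper over both factors by the preceding paragraph. Thus $\hat p$ is meromorphic, and it is bimeromorphic since it is injective on a dense open set.
\end{proof}

\subsection{The structure theorem}

Fix a filling system $\Phi$ which embeds the fundamental domain $A:=\{-\ell\leq t\leq0\}$. Put $W:=W_\Phi$ and $M_0:=M_\Phi\cap\bar Y_0$. By Hironaka's theorem there is a desingularization $\mu:\hat B\to W$, which is an isomorphism over the regular locus, and an effective divisor $E'$ with support $\mu^{-1}(\mathrm{Sing}\,W)$ such that $-E'$ is $\mu$-ample. Since $\pi$ has finite fibers on the compact set $W$, the line bundle
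\begin{equation}\label{N}
{\mathcal N}:=(\pi\circ\mu)^*\cO(r)\otimes\cO(-E')
\end{equation}
is positive for large $r$. Let $\omega_{\hat B}>0$ be its Chern form. We regard $M_0$ as an open subset of full measure of $\hat B$.

\begin{lm}\label{extension}
Let $L$ be a holomorphic Hermitian line bundle on $Y$ which has property (b) on $Y_T$ for some $T>0$. Then $L$ extends from $M_0\setminus\Sigma$ to a topologically trivial holomorphic line bundle $\hat L$ on the interior of $\hat B$. Every holomorphic section of $L$ which is bounded on $Y_0$ extends to a holomorphic section of $\hat L$.
\end{lm}

\begin{proof}
We first show that $\hat B\setminus M_0$ is negligible in the sense of Section \ref{removable}. The map $\hat\Phi:M_0\to W$ extends holomorphically to the complement of the base locus in $\bar Y_0$. Indeed, the trace on $M_0$ of a small ball around a point $x$ of this complement is connected. So it is mapped close to a single point of the finite set $\pi^{-1}(\Phi(x))\cap W$, and Riemann's extension theorem applies. Let $U$ be obtained from this complement by removing $\hat\Phi^{-1}(\mathrm{Sing}\,W)$. We obtain a holomorphic map $\hat\Phi:U\to\hat B\setminus E'$.

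Outside $E'$ one has $\omega_{\hat B}=r(\pi\circ\mu)^*\omega_{FS}+dd^c\psi$, where $\psi$ tends to $-\infty$ along $E'$. So Lemma \ref{mass} applies to
$$\varphi=r\log\sum|s_i|^2+\psi\circ\hat\Phi\ ,\qquad \tau=\hat\Phi^*\omega_{\hat B}+e^{\delta t}g\ ,$$
where the $s_i$ are the sections of $\Phi$. It gives
\begin{equation}\label{integrable}
\int_{M_0}e^{\delta t}g\wedge\omega_{\hat B}^{n-1}<\infty\ ,
\end{equation}
and cut-off functions $\chi_R$ whose energy with respect to $\hat\Phi^*\omega_{\hat B}$ tends to 0. The proper analytic subset $U\setminus M_0$ of $U$ has zero capacity, and $\hat\Phi^*\omega_{\hat B}$ is bounded on the support of $\chi_R$. Multiplying $\chi_R$ by a second cut-off function, we may therefore assume that it has compact support in $M_0$, that it tends to 1 almost everywhere, and that its energy still tends to 0. So $\hat B\setminus M_0$ is negligible.

By (b) and (\ref{integrable}), $\xi$ is an $L^2$ form on $\hat B$. It is $\dbar$-closed on the interior of $\hat B$ by Lemma \ref{remove} (i). On small balls $O_\alpha$ write $\xi=\dbar v_\alpha$, with $v_\alpha\in W^{1,2}_{\rm loc}(O_\alpha)$ smooth on $O_\alpha\cap M_0$. The functions $e^{v_\alpha}$ are holomorphic frames of $L$ on $O_\alpha\cap M_0$, and the differences $v_\alpha-v_\beta$ are holomorphic on $O_\alpha\cap O_\beta$. The exponential of this additive cocycle defines a topologically trivial extension $\hat L$.

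If $s$ is a bounded holomorphic section, then $f=e^{-v_\alpha}s$ is holomorphic on $O_\alpha\cap M_0$ and $\log(1+|f|^2)\leq C(1+|v_\alpha|^2)^{1/2}$. It extends to $O_\alpha$ by Lemma \ref{remove} (iii).
\end{proof}

We can now state our main result.

\begin{thry}\label{main}
Let $X$ be a compact complex manifold of dimension $n\geq2$ with a flexible LCK metric. Then $X\simeq X(\hat B,B,F)$ for a triple as in $(K)$ with the following properties.
\begin{enumerate}[(i)]
\item $\hat B$ and its boundary are connected, and $\hat B$ carries a positive line bundle.
\item The interior of $\hat B$ carries a topologically trivial holomorphic line bundle with finitely many sections which define a generically immersive meromorphic map to a projective space.
\end{enumerate}
This applies in each of the three cases of Proposition \ref{flex}.
\end{thry}

\begin{proof}
The system $\Phi\circ\gamma$ embeds $\Sigma$, and it is a filling system because $\gamma(Y_\epsilon)\subset Y_0$ for small $\epsilon$. Its filling is the closure of $\hat\Phi(M_\Phi\cap Y_{-\ell})$, that is,
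$$W':=W\setminus\{-\ell<t\leq0\}\ .$$
Apply Proposition \ref{filling} (iii) to $\Phi$ and $\Phi\circ\gamma$. It shows that $\gamma$ extends to a bimeromorphic map $W\dashrightarrow W'$. The singular points of $W$ lie in the interior of $W'$. Put $B:=\mu^{-1}(W')$ and let $F:\hat B\dashrightarrow B$ be the induced map. Then $\hat B\setminus\mathring B=A$, and $F=\gamma$ near $\Sigma=\partial\hat B$. So $X(\hat B,B,F)=Y/\langle\gamma\rangle=X$. The line bundle required in (i) is ${\mathcal N}$.

For (ii), take a system given by Proposition \ref{sections} for a non-empty compact set. It is generically immersive, since $Y$ is connected. After pulling it back by a large power of $\gamma$, its line bundle has property (b) on $Y_1$. Now apply Lemma \ref{extension}.
\end{proof}

\subsection{Exact metrics and submanifolds of Hopf manifolds}

By a linear Hopf manifold we mean the quotient of $\C^N\setminus\{0\}$ by a linear automorphism whose eigenvalues have modulus less than 1.

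\begin{thry}\label{exact}
Let $X$ be a compact complex manifold of dimension $n\geq2$ with an exact LCK metric of rank one.
\begin{enumerate}[(i)]
\item One can add a point $p$ at the small end of $Y$ so as to obtain a normal complex space, to which $\gamma$ extends as an automorphism.
\item $X$ embeds holomorphically in a linear Hopf manifold.
\end{enumerate}
\end{thry}

Conversely, a positive dimensional compact submanifold of a linear Hopf manifold has an LCK metric of rank one with potential, and such a metric is exact \cite{OV3}. So the theorem characterizes these submanifolds in dimension $n\geq 2$.

\begin{proof}
{\it Step 1.} Contracting the compact subvarieties of $\hat B$.
\\

By Remark \ref{La} we may assume that the sections $s_i$ of $\Phi$ are sections of some $L_a$. Lemma \ref{extension} extends them to sections $f_i$ of a topologically trivial bundle $\hat L$. These sections define the holomorphic map $\pi\circ\mu$. Hence their common zeros form an effective divisor $E$, and $\hat L\simeq(\pi\circ\mu)^*\cO(1)\otimes\cO(E)$. The divisor $D:=rE+E'$ does not meet $M_0$, so it is compact and lies in $\mathring B$. By (\ref{N}),
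$$c_1(\cO(-D))=c_1({\mathcal N})\ .$$

The support $|D|$ is projective because ${\mathcal N}$ is positive, and $\cO(-D)$ is ample on $|D|$ by the Nakai-Moishezon criterion. By Grauert's criterion (\cite{Gr}, \S3, Satz 8), the connected components of a compact effective divisor with negative normal bundle can be contracted to normal points. Let $\hat V\supset V$ be the spaces obtained in this way from $\hat B\supset B$.

If $C$ is a compact irreducible subvariety of dimension $k>0$ in the interior of $\hat B$, then $-D\cdot{\mathcal N}^{k-1}\cdot C={\mathcal N}^k\cdot C>0$, so $C\subset|D|$. Therefore the compact analytic subsets of the interior of $\hat V$ are finite. The graph of $F:\hat V\dashrightarrow V$ is then finite over both spaces. Since they are normal, $F:\hat V\to V$ is biholomorphic.
\\ \\
{\it Step 2.} Proof of (i).
\\

Put $K:=\bigcap_{k\geq0}F^k(\hat V)$, a non-empty compact set. The formula $\iota(\gamma^kx):=F^k(x)$, for $x\in A$ and $k\geq0$, defines a biholomorphism $\iota:\bar Y_0\to\hat V\setminus K$. It agrees with the inclusion $M_0\subset\hat V$ on $A$, hence on the connected set $M_0$.

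Suppose that some $q\in K$ is not in the finite image of $|D|$, and regard $q$ as a point of $\hat B$. Near $q$ the section $f_i$ is represented by $e^{-v}s_i$, where $v\in W^{1,2}_{\rm loc}$ is one of the functions $v_\alpha$ in the proof of Lemma \ref{extension}. On $M_0$ one has $dd^c(-2\,\Re v)=a\omega\geq0$. By Lemma \ref{remove} (ii), $e^{-v}$ is bounded near $q$. Choose $x_j\in M_0$ converging to $q$. Since $q\in K$, we have $t(x_j)\to-\infty$, so $|s_i(x_j)|\to0$. Thus all the $f_i$ vanish at $q$, which contradicts $q\notin|D|$.

So $K$ is finite. It consists of one point $p$, because $Y$ has only one end at which $t\to-\infty$. Gluing $\hat V$ to $Y$ via $\iota$ gives (i).
\\ \\
{\it Step 3.} Proof of (ii).
\\

Here we follow the method of \cite{OV1}. Let $\mathfrak m$ be the maximal ideal at $p$. Let ${\mathcal H}$ be the Banach space of bounded holomorphic functions on $Y_T\cup\{p\}$ which vanish at $p$. For $T\ll0$ it maps onto $\mathfrak m/\mathfrak m^2$. The operator $\gamma^*$ is compact on ${\mathcal H}$ by Montel's theorem, and it is invertible on $\mathfrak m/\mathfrak m^2$. By the Riesz-Schauder theory, a finite sum ${\mathcal H}'$ of generalized eigenspaces with non-zero eigenvalues already maps onto $\mathfrak m/\mathfrak m^2$. These eigenvalues have modulus less than 1, because $f\circ\gamma^k\to0$ for $f\in{\mathcal H}$.

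The evaluation map to the dual of ${\mathcal H}'$ is equivariant and is an embedding near $p$. It extends by equivariance to $Y\cup\{p\}$. The extension is an injective immersion, since any two points are brought near $p$ by a power of $\gamma$. Passing to the quotient we get (ii).
\end{proof}

\begin{co}\label{sphere}
Let $X$ be a compact LCK manifold of dimension $n\geq2$ which is homotopy equivalent to $S^1\times Q$, where $Q$ is a closed manifold with $b_1(Q)=0$. Then $X$ embeds in a linear Hopf manifold, and it contains a non-separating strictly pseudoconvex hypersurface homotopy equivalent to $Q$. In particular, for $Q=S^{2n-1}$ this hypersurface is a homotopy sphere.
\end{co}

\begin{proof}
Since $b_1(X)=1$, $X$ is not Kähler, so the metric is strict and has rank one. The cohomology of $X$ with coefficients in the local system defined by $\theta$ vanishes by the Künneth formula. So the metric is exact and Theorem \ref{exact} applies.

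Choose a Hermitian norm on the dual of ${\mathcal H}'$ which is strictly contracted by $\gamma$, and let $Y(\rho)\subset Y$ be the set of points of norm less than $\rho$. For small $\rho$ the boundary of $Y(\rho)$ is the link of $p$. It is strictly pseudoconvex, and it projects injectively onto a non-separating hypersurface of $X$. By the conic structure of isolated singularities, $Y(\rho)$ has the homotopy type of the link, and the inclusions $Y(\rho')\subset Y(\rho)$ are homotopy equivalences. For $\rho'\ll\rho$ we have
$$\gamma Y(\rho')\subset Y(\rho')\subset\gamma Y(\rho)\subset Y(\rho)\ ,$$
so these three inclusions are homotopy equivalences too. Hence the link is homotopy equivalent to $Y=\bigcup_k\gamma^{-k}Y(\rho)$, which is homotopy equivalent to $Q$.
\end{proof}

The examples of Brieskorn and Van de Ven \cite{BV} show that, for $n\geq3$, the point $p$ can be singular even when $Q$ is a sphere.

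\begin{re}\label{open}
Three questions are left open. For a non-exact flexible metric, we have not shown that $\partial B$ can be made pseudoconvex, or $F$ holomorphic, after a modification of $X$. We have not extended Theorem \ref{exact} to all exact metrics of higher rank. Finally, for manifolds without a flexible metric, such as the LCK Inoue surfaces, our only result is Theorem \ref{vanishing}.
\end{re}

\section{Appendix}

\subsection{The space of analytic germs}\label{germs}

Let $\cG$ be the set of pairs consisting of a point of $\P^N$ and an irreducible $n$-dimensional analytic germ at this point, and let $\pi:\cG\to\P^N$ be the projection. Let $Z$ be an analytic subset of pure dimension $n$ of an open set $O\subset\P^N$. The points of its normalization $Z^\nu$ are the local branches of $Z$, so $Z^\nu\subset\cG$. If $Z\subset Z'$ are two such subsets of $O$, then $Z^\nu$ is open and closed in $Z'^{\,\nu}$.

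Applying this to the union of two analytic sets, we see that the charts $Z^\nu$ make $\cG$ a Hausdorff normal complex space, with uncountably many components. The map $\pi$ is holomorphic with discrete fibers. Each $Z^\nu$ is open and closed in $\pi^{-1}(O)$, and is proper over $O$. The expression ``almost everywhere'' on $\cG$ is understood in each chart.

A holomorphic immersion $\Phi:M\to\P^N$ of an $n$-dimensional manifold lifts to a local biholomorphism $\hat\Phi:M\to\cG$, which sends $x$ to the image of the germ $(M,x)$.

\begin{lm}\label{count}
Suppose that $\Phi_*[M]$ has finite mass, and that its restriction to $O$ is a holomorphic chain $\sum_jn_j[Z_j]$, with $Z_j$ distinct and irreducible. Then $\#\hat\Phi^{-1}(\zeta)=n_j$ for almost every $\zeta\in Z_j^\nu$, and $\#\hat\Phi^{-1}(\zeta)=0$ for almost every $\zeta\in\pi^{-1}(O)\setminus\bigcup_jZ_j^\nu$.
\end{lm}

\begin{proof}
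Compute the trace measure of $\Phi_*[M]$ by the area formula, and compare it with that of the chain. We get $\#\Phi^{-1}(y)=\sum_jn_j{\bf 1}_{Z_j}(y)$ for almost every $y\in O$ with respect to the $2n$-dimensional Hausdorff measure. Two locally closed analytic sets of pure dimension $n$ have the same germ, and this germ is smooth, at almost all their common points. Since $M$ is covered by countably many open sets on which $\Phi$ is an embedding, it follows that $\hat\Phi^{-1}(\zeta)=\Phi^{-1}(\pi(\zeta))$ for almost every $\zeta$. Likewise, for almost every $\zeta$ one has $\zeta\in Z_j^\nu$ if and only if $\pi(\zeta)\in Z_j$.
\end{proof}

\subsection{Removable singularities}\label{removable}

Call a closed subset $Z$ of a complex manifold {\it negligible} if there are smooth functions $0\leq\chi_j\leq1$, vanishing near $Z$, such that $\chi_j\to1$ almost everywhere and $d\chi_j\to0$ in $L^2_{\rm loc}$.

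\begin{lm}\label{remove}
Let $Z$ be a negligible subset of a ball $O\subset\C^n$.
\begin{enumerate}[(i)]
\item Let $P$ be $d$ or $\dbar$, and let $\alpha$ be a smooth form on $O\setminus Z$ with $\alpha,P\alpha\in L^2_{\rm loc}(O)$. Then $P\alpha$ is also the derivative of $\alpha$ on $O$ in the sense of distributions.
\item A smooth subharmonic function $w$ on $O\setminus Z$ with $w,dw\in L^2_{\rm loc}(O)$ is bounded above near every point of $O$.
\item Let $f$ be holomorphic on $O\setminus Z$, and suppose that $\log(1+|f|^2)\leq h$, where $h\in W^{1,2}_{\rm loc}(O)$ is smooth on $O\setminus Z$. Then $f$ extends holomorphically to $O$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) One has $\chi_j\alpha\to\alpha$ and $P(\chi_j\alpha)\to P\alpha$ in $L^1_{\rm loc}$.

(ii) For a test function $\zeta\geq0$ one has $\int\langle dw,d(\zeta\chi_j)\rangle\leq0$. In the limit $\int\langle dw,d\zeta\rangle\leq0$. By (i), $w$ is subharmonic on $O$ in the sense of distributions.

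(iii) The function $w:=\log(1+|f|^2)$ is non-negative and subharmonic on $O\setminus Z$. So it satisfies Caccioppoli's inequality $\int\vartheta^2|dw|^2\leq4\int w^2|d\vartheta|^2$ for test functions $\vartheta$ on $O\setminus Z$. Take $\vartheta=\zeta\,\chi_j\,\kappa(h/k)$, where $\zeta$ is a test function on $O$, $0\leq\kappa\leq 1$, $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$. Since $w\leq h\leq2k$ on the support of $\vartheta$, we get
$$\int\vartheta^2|dw|^2\leq C\int\big(h^2|d\zeta|^2+k^2\zeta^2|d\chi_j|^2+\zeta^2|dh|^2\big)\ .$$
Letting $j\to\infty$ and then $k\to\infty$, we obtain $dw\in L^2_{\rm loc}(O)$. By (ii), $f$ is locally bounded on $O$, and by (i) it is holomorphic on $O$.
\end{proof}

\end{document}
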